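\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\sO}{\mathscr O}
\newcommand{\hO}{\widehat{\mathscr O}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hilb}{\mathsf{Hilb}}
\newcommand{\SP}{\mathsf{SP}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\cHom}{\mathcal H\mathsf{om}}
\newcommand{\GL}{\mathsf{GL}}
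\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\length}{length}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\title{Hilbert schemes of curves on rational surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the punctual Hilbert schemes of any curve on a rational surface singularity have polynomial point counts, and that the polynomials depend only on the embedded topological type of the curve. The same holds for punctual moduli spaces of stable pairs. The curve may have any number of branches, and it need not be reduced or Gorenstein. In particular, the theorem covers all plane curves and all space curves lying on Du Val surfaces. We also show that topological invariance for stable pairs characterizes rational singularities among complex normal surface singularities. The proof rests on an adelic mean value identity along the exceptional curves of a resolution.
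\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Euler numbers of the punctual Hilbert schemes of a reduced plane curve singularity can be read from the HOMFLY polynomial of its link. This was conjectured by Oblomkov and Shende \cite{OS} and proved by Maulik \cite{Mau}. The refinement proposed in \cite{ORS} would make the weight polynomials topological invariants as well, but Su \cite{Su} has recently given a counterexample to it. Their invariance therefore needs a different explanation. Polynomial point counts are known for the Hilbert schemes of torus knot singularities \cite{ORS}, and for tamely ramified affine Springer fibers \cite{KT}. The strongest result known to us is due to Oblomkov \cite{Ob1,Ob2}: for a plane branch, the Quot schemes of free modules over the normalization have polynomial classes determined by the multiplicity sequence. That theorem covers neither Hilbert schemes nor curves with several branches. Non-reduced nodes are studied in \cite{Luan,HJO}.

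Much less is known outside the plane. Motivic Hilbert zeta functions of reduced curves are rational \cite{BRV}. Diaconescu, Porta, Sala and Vosoughinia \cite{DPSV} used flops to compute the Euler numbers for a family of torus-invariant complete intersections on the surfaces $xy=z^d$. They asked which space curves admit a general theory, whether one can treat other surface singularities and non-reduced curves, and whether any relation with links survives.

This paper gives such a theory for all curves on rational surface singularities. The relevant topological object is the link of the curve inside the link of the surface.

\subsection{Main results}

Let $\Bbbk$ be $\C$ or a finite field. Let $X=\operatorname{Spec}R$, where $(R,\fm)$ is a complete normal local $\Bbbk$-algebra of dimension two with residue field $\Bbbk$. A \emph{curve} on $X$ is a nonzero effective Weil divisor $C$, with its natural scheme structure. Let $Q$ be the total ring of fractions of $\sO_C$. We study the projective schemes of $\sO_C$-modules
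\[
\Hilb^n(C)=\{I\subset\sO_C:\dim\sO_C/I=n\},\qquad
\SP^n(C)=\{\sO_C\subset M\subset Q:\dim M/\sO_C=n\}.
\]
The second is the punctual moduli space of stable pairs supported scheme-theoretically on $C$.

A \emph{split good resolution} of $(X,C)$ is a resolution $\pi\colon Y\to X$ with nonempty exceptional divisor such that the reduced total transform of $C$ has simple normal crossings, its crossing points are $\Bbbk$-rational, and the exceptional curves are geometrically irreducible. One always exists after a finite extension of $\Bbbk$. Its \emph{graph} $\Gamma$ is the dual graph, with genera and self-intersections, together with one arrow for each branch of $C$, labelled by the multiplicity of that branch in $C$. Over $\C$ this is the plumbing diagram of the link of $C$ in the link of $X$ \cite{Neu}. As usual, two pairs have the same \emph{embedded topological type} if they admit resolutions with the same graph. The surface $X$ is \emph{rational} if $H^1(Y,\sO_Y)=0$. Smooth germs and complex quotient singularities are rational.

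\begin{maintheorem}\label{thm:A}
For every graph $\Gamma$ and every $n\geq0$ there are polynomials $H_{\Gamma,n},P_{\Gamma,n}\in\Z[q]$ with the following property. Let $C$ be a curve on a rational surface singularity, admitting a split good resolution with graph $\Gamma$.
\begin{enumerate}
\item If $\Bbbk=\F_q$, in any characteristic, then
\[
\#\Hilb^n(C)(\F_q)=H_{\Gamma,n}(q),\qquad \#\SP^n(C)(\F_q)=P_{\Gamma,n}(q).
\]
\item If $\Bbbk=\C$, then the Hodge--Deligne polynomials of $\Hilb^n(C)$ and $\SP^n(C)$ are $H_{\Gamma,n}(uv)$ and $P_{\Gamma,n}(uv)$.
\end{enumerate}
\end{maintheorem}

Thus $\sum_nH_{\Gamma,n}(q)t^n$ is an invariant of algebraic links in links of rational singularities. For reduced curves on a smooth surface, Maulik's theorem identifies its value at $q=1$ with the lowest coefficient of the HOMFLY polynomial, up to normalization.

\begin{remark*}
For reduced curves on rational surface singularities, topological formulas were known for the delta invariant \cite{CLMN} and for Poincar\'e series of valuation filtrations \cite{CDG}. To our knowledge, for singular $X$ the invariance in Theorem~\ref{thm:A} is new even for Euler numbers.
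\end{remark*}

\begin{maincorollary}\label{cor:B}\hfill
\begin{enumerate}
\item Theorem~\ref{thm:A} applies to every curve in $(\C^3,0)$ lying on a Du Val surface. In particular, it applies to every reduced space curve whose ideal contains a function with quadratic part of rank at least two.
\item Let $\overline C$ be an integral projective complex curve of geometric genus $g$. Suppose that its germ at each singular point $p$ lies on a rational surface singularity, with graph $\Gamma_p$. Then its compactified Jacobian has Hodge--Deligne polynomial
\[
(1-u)^g(1-v)^g\prod_pJ_{\Gamma_p}(uv),
\]
where $J_\Gamma\in\Z[q]$ depends only on $\Gamma$.
\end{enumerate}
\end{maincorollary}

The class of surfaces in Theorem~\ref{thm:A} cannot be enlarged.

\begin{maintheorem}\label{thm:C}
A complex normal surface singularity $X$ is rational if and only if the Euler numbers $\chi(\SP^n(C))$, $n\geq0$, of reduced curves $C\subset X$ depend only on the embedded topological type.
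\end{maintheorem}

\subsection{Strategy of the proof}

We work over $\F_q$. First we lift each fractional ideal $M$ to a one-dimensional sheaf on $Y$. Rationality implies that the lifts are characterized by global generation together with a condition on the splitting types of certain bundles on the exceptional lines. The construction is modelled on full sheaves \cite{AV}, and on the torsion pair of \cite{BS} that is used in \cite{DPSV}.

Next we present each lift as a quotient of $\sO_Y^r$ and choose flags on the restrictions of the kernel to the exceptional lines. The splitting conditions then become numerical. At the generic point of each line we obtain a pair of affine flags and a vector, and such triples form homogeneous spaces under a unipotent group. A second use of rationality shows that the number of rational points with given local behavior is \emph{exactly} an adelic volume. The count becomes a sum of coefficients of Euler products, in which the analytic moduli of $(X,C)$ do not appear. Factorizations of this kind for nilpotent endomorphisms of bundles are due to Schiffmann \cite{Sch} and Mellit \cite{Mel}.

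Finally we show that the local factors are rational functions of $q$. We move between the two affine flags along a gallery, as in the Gindikin--Karpelevich computation and its two-dimensional version \cite{Kap}. The gallery is chosen so that the vector is involved in only one step. That step is controlled by the mirabolic Hecke bimodules of Travkin \cite{Tr} and Finkelberg--Ginzburg--Travkin \cite{FGT}.

\subsection{Explicit examples}

Theorem~\ref{thm:A} allows one to replace a curve by any curve of the same type. For example, consider any branch on $xy=z^d$ along which $x$ and $z$ have coprime orders $a$ and $b$. It need not admit a torus action. We show in \S\ref{sec:examples} that $\chi(\Hilb^n)$ is the number of ideals of colength $n$ in the semigroup $\langle a,b,db-a\rangle$. For large $n$ this is the number of Dyck paths with a bound on the length of their runs. The computation in \cite[Theorem~E]{DPSV} thereby extends from monomial curves to their whole topological classes.

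\subsection{Open questions}

We do not prove that the identities of Theorem~\ref{thm:A} hold in the Grothendieck ring of varieties, and we make no claim about purity. For singular $X$, we do not identify $\sum_nH_{\Gamma,n}(q)t^n$ with a previously known quantum invariant. A skein-theoretic description at $q=1$ would be especially interesting.

\subsection{Outline}

In \S\ref{sec:setup} we state a counting theorem that contains both cases of Theorem~\ref{thm:A}(1). The lifts are constructed in \S\ref{sec:lifts}. The local theory occupies \S\ref{sec:chambers} and \S\ref{sec:local}, and the mean value identity is proved in \S\ref{sec:mean}. We prove Theorem~\ref{thm:A} in \S\ref{sec:proof} and Theorem~\ref{thm:C} in \S\ref{sec:converse}. Corollary~\ref{cor:B} and the examples are in \S\ref{sec:examples}.

\section{Geometric setup}\label{sec:setup}

Through \S\ref{sec:proof}, the surface $X$ is rational and $\pi\colon Y\to X$ is a split good resolution of $(X,C)$. We denote the exceptional curves by $E_i$, $i\in I$, and their sum by $E$. The strict transform of $C$ is $\widetilde C=\sum_{j\in J}\mu_jE_j$. A \emph{node} is a point lying on two of the curves $E_i$, $i\in I\sqcup J$. A \emph{cycle} is a divisor supported on $E$. A line bundle is \emph{nef} if it has nonnegative degree on every exceptional curve.

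\subsection{Rational singularities}

We use the following standard facts; see \cite{Ar1} and \cite[Theorem~12.1]{Lip}. The curve $E$ is a tree of projective lines. The functor $H^2(Y,-)$ vanishes on coherent sheaves, so globally generated coherent sheaves have $H^1=0$. Nef line bundles are globally generated. Finally, $\fm\sO_Y=\sO_Y(-Z)$, where $Z$ is the least nonzero effective cycle with $-Z$ nef.

\begin{lemma}\label{lem:sequence}
For every $i\in I$ there is a sequence of cycles $D_1=E_i<D_2<\cdots$ that contains $E$ and eventually exceeds every cycle, such that $D_{k+1}=D_k+E_{i_k}$ and $D_k\cdot E_{i_k}\leq1$.
\end{lemma}

\begin{proof}
This is Laufer's computation sequence \cite{Lau}. Starting from $E_i$, add adjacent new components until $E$ is reached. Then continue to add components that meet the current cycle positively. The process stops at $Z$. We have $\chi(\sO_{D+E_l})=\chi(\sO_D)+1-D\cdot E_l$, and $\chi(\sO_D)\geq1$ for all $D>0$. Hence every intersection number so far is $1$. Now repeat the same additions periodically, using that $-Z$ is nef.
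\end{proof}

\begin{lemma}\label{lem:linebundles}
Let $\cP$ be a line bundle on $Y$. The graph $\Gamma$ and the degrees of $\cP$ determine $h^1(\cP)$. They also determine a cycle $D'$ such that $\cP(-D')$ is nef and $H^0(Y,\cP(-D'))=H^0(Y\smallsetminus E,\cP)$.
\end{lemma}

\begin{proof}
The cycles $D$ with $\cP(-D)$ nef form a set that is bounded below, closed under componentwise minimum, and contains effective cycles. It contains the exceptional part of the divisor of every nonzero section of $\cP$ over $Y\smallsetminus E$. Its least element is the required $D'$. If $D''$ is its least effective element, then $H^0(\cP(-D''))=H^0(\cP)$ and $H^1(\cP(-D''))=0$. Therefore $h^1(\cP)=-\chi(\cP|_{D''})$.
\end{proof}

\subsection{The counting problem}

A \emph{fractional ideal} is a finitely generated $\sO_C$-submodule of $Q$ that spans $Q$. Fix a nef line bundle $\cN$ on $Y$ and a trivialization of $\cN|_{\widetilde C}$. Let $M_0\subset\sO_{\widetilde C}\subset Q$ be the image of $H^0(\cN)$. Since $H^1(\cN)=0$,
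\begin{equation}\label{eq:delta}
\dim\sO_{\widetilde C}/M_0=h^1(\cN(-\widetilde C)).
\end{equation}

\begin{definition}
Consider a quantity defined over finite fields and depending on some discrete data. It is \emph{universal} if, for each value of those data, it is obtained by evaluating a fixed rational function at the cardinality of the field. The function is required to have rational coefficients and no poles in $(1,\infty)$.
\end{definition}

The only discrete data that we attach to $(Y,\widetilde C,\cN)$ are $\Gamma$ and the degrees of $\cN$.

\begin{theorem}\label{thm:count}
For each $n$, the number of fractional ideals $M\supset M_0$ with $\dim M/M_0=n$ is universal.
\end{theorem}

For $\cN=\sO_Y$ this counts the points of $\SP^n(C)$. To obtain $\Hilb^n(C)$, apply Lemma~\ref{lem:linebundles} to $\cP=\omega_Y(\widetilde C)$ and take $\cN=\cP(-D')$. Then $M_0\simeq\omega_X(C)/\omega_X$ is the canonical module of $C$. By duality, $I\mapsto(M_0:I)$ is a bijection from ideals of colength $n$ to the modules counted in Theorem~\ref{thm:count}.

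\section{Framed sheaves on the resolution}\label{sec:lifts}

In this section we replace fractional ideals by quotients of $\sO_Y^r$. From here until \S\ref{subsec:complex} we take $\Bbbk=\F_q$.

\subsection{Negative sheaves}

A coherent sheaf $\cF$ on $Y$ is \emph{negative} if $\Hom(\sO_{E_i}(-1),\cF)=0$ for all $i\in I$. Such a sheaf has no nonzero subsheaf of finite length. A \emph{framing} of $\cF$ is an isomorphism with $\sO_{\widetilde C}$ over $Y\smallsetminus E$.

\begin{lemma}\label{lem:negative}
A nonzero negative sheaf $\cG$ supported on $E$ satisfies $H^0(\cG)=0$ and $H^1(\cG)\neq0$.
\end{lemma}

\begin{proof}
Put $\cG[D]=\cHom(\sO_D,\cG)$. Each $\cG[E_l]$ is a sum of line bundles of degree at most $-2$. Choose $i$ with $\cG[E_i]\neq0$, and filter $\cG$ by the subsheaves $\cG[D_k]$, with $D_k$ as in Lemma~\ref{lem:sequence}. The quotient $\cG[D_{k+1}]/\cG[D_k]$ embeds in $\cG[E_{i_k}]\otimes\sO_Y(D_k)$, so it has no sections. Thus all the graded pieces have $H^0=0$ and $\chi\leq0$. The first has $\chi<0$.
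\end{proof}

\begin{proposition}\label{prop:lift}
The assignment $\cF\mapsto H^0(\cF)$ is a bijection from isomorphism classes of framed, negative, globally generated sheaves to fractional ideals. Write $M\mapsto\cF_M$ for its inverse. Then $M\supset M_0$ if and only if the map $\cN\to\sO_{\widetilde C}\simeq\cF_M$ over $Y\smallsetminus E$ extends to $Y$. Such an extension is unique.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:negative}, a framed negative sheaf $\cF$ has $H^0(\cF)\subset Q$. Moreover, a map from a sheaf with $H^1=0$ to $\cF$ vanishes as soon as its image is supported on $E$.

Given $M$, let $\cT\subset\pi^*M$ be the largest subsheaf supported on $E$ with $H^1(\cT)=0$, and put $\cF_M=\pi^*M/\cT$. This sheaf is framed and globally generated, and it is negative by maximality of $\cT$. A presentation of $M$ writes $\pi^*M$ as a quotient of some $\sO_Y^a$ by a globally generated subsheaf. Hence $M\to H^0(\pi^*M)$ is onto. So is $H^0(\pi^*M)\to H^0(\cF_M)$, and therefore $H^0(\cF_M)=M$.

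Conversely, let $\cF$ be framed, negative and globally generated, and put $M=H^0(\cF)$. The surjection $\pi^*M\to\cF$ factors through $\cF_M$. The kernel of $\cF_M\to\cF$ is negative, is supported on $E$, and has $H^1=0$. It vanishes by Lemma~\ref{lem:negative}.

Finally, the kernel of $\pi^*H^0(\cN)\to\cN$ is supported on $E$ and has $H^1=0$. If $M\supset M_0$, the map $\pi^*H^0(\cN)\to\cF_M$ therefore factors through $\cN$. The converse is clear. Uniqueness follows from $H^1(\cN)=0$.
\end{proof}

\subsection{Presentations}

Let $\Pi_r(M)$ be the probability that $r$ independent Haar-random elements of $M$ generate the sheaf $\cF_M$. Put
\[
S_r=\sum_{M\supset M_0,\ \dim M/M_0=n}\Pi_r(M).
\]

\begin{lemma}\label{lem:vandermonde}
If $S_r$ is universal for every $r\geq2$, then Theorem~\ref{thm:count} holds.
\end{lemma}

\begin{proof}
Since $M$ is Cohen--Macaulay, $g=\dim M/\fm M$ is at most the multiplicity $e=Z\cdot\widetilde C$ of $C$. By Nakayama's lemma, whether a tuple generates $\cF_M$ depends only on its span in $M/\fm M$, and a tuple spanning $M/\fm M$ does generate. Put $t=q^{-r}$. The probability of spanning a given subspace of dimension $d$ is $t^{g-d}\prod_{0\leq l<d}(1-q^lt)$. Hence $S_r=\sum_{l=0}^ea_lq^{-rl}$, where the $a_l$ are independent of $r$ and $a_0$ is the required count. Solve for $a_0$ using $r=2,\dots,e+2$.
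\end{proof}

Now let $\cR\subset\sO_Y^r$ be a locally free subsheaf of rank $r$, and put $\cF=\sO_Y^r/\cR$. Let $\cS_i$ be the kernel of $\cR|_{E_i}\to\sO_{E_i}^r$. Then $\cHom(\sO_{E_i},\cF)\simeq\cS_i(E_i)$. Thus
\begin{equation}\label{eq:negative}
\cF\text{ is negative}\iff\text{every summand of $\cS_i$ has degree}\leq-2-E_i^2,\text{ for all }i\in I.
\end{equation}

Call a complete flag of subbundles of $\cR|_{E_i}$ \emph{admissible} if it contains $\cS_i$ and the degrees of its successive quotients are non-increasing within $\cS_i$ and within $\cR|_{E_i}/\cS_i$. The degrees are listed starting from the smallest subbundle. On $\PP^1$, a flag with non-increasing degrees splits. Consequently $\bigoplus_d\sO(d)^{m_d}$ has exactly $\prod_d[m_d]_q!$ such flags, and their degrees give its splitting type. So the degrees of admissible flags determine both the number of admissible flags and the truth of \eqref{eq:negative}.

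\section{Chambers and galleries}\label{sec:chambers}

This section describes the data seen at the generic point of one curve $E_i$.

\subsection{Marked chambers}

Let $K$ be a field and $B=K[[y]]$. Let $e_0,\dots,e_{r-1}$ be a basis of $B^r$, and index the \emph{monomials} by $\eps_{a+rm}=y^me_a$. A \emph{chamber} is a decreasing sequence $\Lambda=(\Lambda_a)_{a\in\Z}$ of lattices in $B[y^{-1}]^r$ such that $\Lambda_a$ has index $a$ relative to $B^r$ and $\Lambda_{a+r}=y\Lambda_a$. A chamber containing a given lattice amounts to a complete flag in the reduction of that lattice modulo $y$.

Let $w$ be an affine permutation, that is, a bijection of $\Z$ with $w(a+r)=w(a)+r$ and $\sum_{a=0}^{r-1}(w(a)-a)=0$. Let $\Lambda^w_a$ be spanned by the $\eps_{w(a')}$ with $a'\geq a$. The chamber $\Lambda^1$ is the \emph{standard} one. Put
\[
G=\{g\in\GL_r(B):(g-1)\Lambda^1_a\subset\Lambda^1_{a+1}\text{ for all }a\}.
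\]
By the Bruhat decomposition, each chamber lies in $G\Lambda^w$ for a unique $w$. Write $\alpha\prec\beta$ if $\alpha<\beta$ and $w^{-1}(\alpha)<w^{-1}(\beta)$. The stabilizer of $\Lambda^w$ in $G$ is $H_w=1+\fh_w$, where $\fh_w$ is the $B$-span of the elementary matrices $\eps_\alpha\mapsto\eps_\beta$ with $\alpha\prec\beta$.

A \emph{marked chamber} is a triple $\xi=(\Lambda,b,s)$ with $\Lambda_b\subset B^r$ and $s\in B^r/\Lambda_b$. Use $G$ to arrange $\Lambda=\Lambda^w$, and expand $s$ in the monomials outside $\Lambda_b$. Let $A$ be the set of $\prec$-minimal indices with nonzero coefficient, and let $c=(c_\alpha)_{\alpha\in A}$ be these coefficients. The elements of $A$ are distinct modulo $r$. We call $\tau=(w,b,A)$ the \emph{type} of $\xi$. Define lattices
\[
U'=\Lambda_b+\langle\eps_\beta:\beta\succ\alpha\text{ for some }\alpha\in A\rangle,\qquad
U=U'+\langle\eps_\alpha:\alpha\in A\rangle.
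\]

\begin{lemma}\label{lem:orbits}
The pair $(\tau,c)$ is well defined. The marked chambers with given $(\tau,c)$ form one $G$-orbit $\Xi_{\tau,c}$. The fiber of $\Xi_{\tau,c}\to G/H_w$ over $\Lambda^w$ is a coset of $U'/\Lambda_b$.
\end{lemma}

\begin{proof}
We have $\fh_wU\subset U'$. If $\alpha\in A$ and $\alpha\prec\beta$, the matrix $\eps_\alpha\mapsto\eps_\beta$ sends $s$ to a unit multiple of $\eps_\beta$, because no $\eps_{\alpha-mr}$ with $m>0$ occurs in $s$. Thus $\fh_ws=U'/\Lambda_b$, and $H_ws=s+U'/\Lambda_b$.
\end{proof}

The group $G$ acts on $\Xi_{\tau,c}$ through a finite-dimensional congruence quotient. This quotient and the stabilizers in it have the form $1+(\text{a nilpotent algebra})$, so they are split connected unipotent groups over $K$.

\begin{example}\label{ex:branch}
Let $\mu\geq1$. Take $b=\mu$ and $A=\{0\}$, and let $w(\mu),\dots,w(\mu+r-1)$ be $1,\dots,r-1,\mu r$. Then $\Lambda^w_b=\langle y^\mu e_0,e_1,\dots,e_{r-1}\rangle$. Marked chambers of this type correspond bijectively to maps $m=(m_0,\dots,m_{r-1})\colon B^r\to B/y^\mu$ such that $m_0$ is a unit and $y$ divides the other $m_a$. Here $\Lambda_b=\ker m$ and $m(s)=1$, the flag is induced by $\Lambda^1$, and $c$ is $m_0^{-1}$ modulo $y$.
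\end{example}

\subsection{Galleries}

\begin{lemma}\label{lem:gallery}
Let $r\geq2$. For each type there is a sequence of affine permutations $1=w_0,\dots,w_\ell=w$ with the following properties.
\begin{enumerate}
\item Each step reverses the values in a block of $\rho\leq r$ consecutive positions $a,\dots,a+\rho-1$, and in its translates by $r$. Before the step, the values in the block are increasing.
\item There is a distinguished \emph{middle step}, in which the set of values is $A$ and the lattice in position $a$ is $U$. All the other steps have $\rho=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify an affine permutation with the periodic total order in which it lists $\Z$. The $r$ indices of the monomials in $U\smallsetminus yU$ include $A$. List $A$ in increasing order and then the others in increasing order, and extend periodically. Call this order $v$. Let $v'$ be obtained from $v$ by reversing $A$.

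The index sets of the lattices $y^mU$ are upward closed for $\prec$, and $A$ consists of minimal indices of $U$. Hence $v$ and $v'$ refine $\prec$. The inversion sets therefore satisfy
\[
\operatorname{Inv}(v)\subset\operatorname{Inv}(v')\subset\operatorname{Inv}(w).
\]
Two affine permutations with nested inversion sets are joined by adjacent transpositions, each of which adds one inversion. Use such chains from $1$ to $v$ and from $v'$ to $w$.
\end{proof}

We fix one such sequence for each type. The middle step does not change the permutation when $|A|\leq1$. Since the groups $H_{w_t}$ decrease, a marked chamber with $\Lambda=g\Lambda^w$ has a well-defined \emph{gallery} $(g\Lambda^{w_t})_t$ and well-defined lattices $gU$, $gU'$. We denote the latter again by $U$, $U'$. We obtain a tower
\begin{equation}\label{eq:tower}
\Xi_{\tau,c}\longrightarrow G/H_{w_\ell}\longrightarrow\cdots\longrightarrow G/H_{w_0}=\mathrm{pt}.
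\end{equation}
A step of the gallery consists of choosing a flag in $\Lambda_a/\Lambda_{a+\rho}$ opposite to the current one. These choices form a torsor under the unipotent group of the current flag.

\subsection{Two flags and a vector}

Consider triples $(\Lambda,\Lambda',s)$ of one of two kinds: two chambers over $\F_q[[z]]$ and a vector in $\F_q((z))^r$, or two complete flags and a vector in $\F_q^r$. The proof of Lemma~\ref{lem:orbits} applies with $\Lambda_b$ replaced by zero. So in a suitable basis the triple is $(\Lambda^1,\Lambda^w,\sum_{\alpha\in A}\eps_\alpha)$. We call $(w,A)$ its type. A function on triples is \emph{universal} if its value is a universal quantity depending only on the type. The next lemma follows from the formulas in \cite{Tr,FGT}; we include a direct proof.

\begin{lemma}\label{lem:hecke}
If $f$ is universal, then so is $(\Lambda,\Lambda',s)\mapsto\sum f(\Lambda'',\Lambda',s)$, where $\Lambda''$ has a fixed relative position to $\Lambda$. The same holds for the second argument.
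\end{lemma}

\begin{proof}
By symmetry, and by factoring the relative position into simple reflections, it suffices to vary one member $\Lambda_a$, together with its translates, in its pencil. The type of a triple is determined by the lengths of $(\Lambda_k+\Lambda'_l)/\Lambda'_l$ and by the set of $(k,l)$ with $s\in\Lambda_k+\Lambda'_l$. In the normal form, these depend only on whether the chosen line in $\Lambda_{a-1}/\Lambda_{a+1}$ is spanned by $(1,0)$, by $(0,1)$, by $(1,1)$, or by none of them. The four cases occur $1$, $1$, $1$ and $q-2$ times, and the resulting types do not depend on the field.
\end{proof}

Let $\fo=\F_q[[z]]$ and let $W$ be a free $\fo$-module of rank $\rho$. Let $L_\bullet$ and $L'_\bullet$ be complete flags of saturated submodules, indexed by rank, which are generically opposite. Let $s\in W$. Define the \emph{defects}
\begin{equation}\label{eq:defects}
\begin{aligned}
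d_k&=\length W/(L_k+L'_{\rho-k}) &&(0<k<\rho),\\
d'_k&=\length W/(L_{k-1}+L'_{\rho-k}+\fo s) &&(1\leq k\leq\rho).
\end{aligned}
\end{equation}
Fix $L$, and let $N$ be its unipotent group over $\F_q((z))$. The flags $L'$ form an $N$-torsor. Give it the Haar measure for which the flags with all $d_k=0$ have volume one. Give $W$ the Haar probability measure. Bars will denote reduction modulo $z$.

\begin{lemma}\label{lem:block}
The measure of the set of pairs $(L',s)$ with given finite defects and given reduction $(\bar L',\bar s)$ is a universal function of $(\bar L,\bar L',\bar s)$.
\end{lemma}

\begin{proof}
The measure is invariant under the stabilizer of $L$ in $\GL(W)$, so it depends only on the type of the reduction. By the orbit description, the number of reductions of a given type has the form $q^a(q-1)^{b}$, with $a,b$ determined by the type. We may therefore prescribe only that type.

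Take $W=\fo^\rho$ with $L$ a coordinate flag. Let $L^-$ be the opposite coordinate flag, with unipotent group $N^-$. Write $L'=gL^-$ with $g\in N$, and apply $g^{-1}$. We obtain a lattice $W'\in N\fo^\rho$ and a vector $s'\in W'$, and each lattice arises from a set of $g$ of volume one. Prescribing the $d_k$ amounts to requiring $W'\in N^-z^\lambda\fo^\rho$, where $\sum\lambda_k=0$ and $d_k=\lambda_{k+1}+\dots+\lambda_\rho$. Prescribing the $d'_k$ then fixes the orders of the coordinates of $s'$. The vectors with these orders form a single orbit of the diagonal matrices over $\fo$, of universal volume. So it suffices to count, for a fixed vector $s_0$ whose coordinates are powers of $z$, the lattices
\begin{equation}\label{eq:MV}
W'\in N\fo^\rho\cap N^-z^\lambda\fo^\rho
\end{equation}
that contain $s_0$ and for which $(L,L^-,s_0)$ has reduction of the given type in $W'/zW'$.

Put $d=\max(0,d_1,\dots,d_{\rho-1})$. The projection onto $L_k$ along $L^-_{\rho-k}$ maps $W'$ into $z^{-d}W'$, and hence so does every coordinate projection. It follows that $z^d\fo^\rho\subset W'\subset z^{-d}\fo^\rho$. Thus the elements of $N$ and $N^-$ needed in \eqref{eq:MV} have entries of order at least $-2d$.

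Choose monomial chambers $\Lambda^+$, $\Lambda^-$ whose pro-unipotent stabilizers $G^+$, $G^-$ contain all such elements of $N$, $N^-$ respectively. The Iwahori factorization gives
\[
G^+\fo^\rho=(G^+\cap N)\fo^\rho,\qquad G^-z^\lambda\fo^\rho=(G^-\cap N^-)z^\lambda\fo^\rho.
\]
The set \eqref{eq:MV} is therefore the intersection of these two orbits. For $W'$ in it, the chambers $\Lambda^+$ and $\Lambda^-$ induce the flags $\bar L$ and $\bar L^-$ on $W'/zW'$.

Attach to $W'\in G^+\fo^\rho$ the chamber $\Lambda$ defined by $W'$ and $\bar L$. This identifies $G^+\fo^\rho$ with the set of chambers in a fixed relative position to $\Lambda^+$. All the remaining conditions depend only on the type of $(\Lambda,\Lambda^-,s_0)$. The count is universal by Lemma~\ref{lem:hecke}.
\end{proof}

\section{Local volumes}\label{sec:local}

We now place a marked chamber on each curve $E_i$ and study the result near one closed point of $E$.

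\subsection{Configurations}

Fix $r\geq2$ and types $\tau=(\tau_i)_{i\in I\sqcup J}$. For $j\in J$ we always take the type of Example~\ref{ex:branch} with $\mu=\mu_j$.

Let $B_i$ be the completed local ring of $Y$ at the generic point of $E_i$, and let $K_i$ be its residue field. For $j\in J$, the field $K_j$ is local. For $i\in I$, the infinitesimal neighborhoods of $E_i$ retract onto $E_i$, since the obstruction groups $H^1(T_{E_i}(-kE_i))$, $k\geq1$, vanish. We fix compatible retractions, so that $B_i=K_i[[y]]$. The monomial $\eps_\alpha$ is a rational section of the \emph{standard line bundle}
\[
\cL_\alpha=\sO_{E_i}(-\lfloor\alpha/r\rfloor E_i).
\]
If $\Lambda=g\Lambda^v$ with $g\in G$, then $g$ identifies $\Lambda_a/\Lambda_{a+1}$ with the generic fiber of $\cL_{v(a)}$. This identification is independent of the choice of $g$.

A \emph{configuration} consists of a matrix $\kappa_j\in\GL_r(\hO_{Y,x_j})$ for each $j\in J$, where $x_j=E_j\cap E$, and a marked chamber $\xi_i$ of type $\tau_i$ over $B_i$ for each $i\in I\sqcup J$. Types are taken relative to the standard basis for $i\in I$, and relative to the columns of $\kappa_j$ for $j\in J$. The vectors $s_i$ are twisted by $\cN^{-1}$, so each $c_\alpha$ is a nonzero rational section of $\cL_\alpha\otimes\cN^{-1}$.

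Let $x\in E$ be a closed point, with completed local ring $\hO_x$ and residue field of cardinality $q_x$. Trivialize $\cN$ near $x$. A \emph{local configuration} is defined in the same way, using only the one or two curves through $x$, and replacing $K_i$ by its completion at $x$.

On the local points of $\Xi_{\tau_i,c}$ we use the measure $d\xi$ of the $G$-invariant volume form normalized by the monomial basis of the tangent space at a point over $\Lambda^w$. Here $y$ is a local equation of $E_i$ at $x$. This measure is the product of Haar measures on the fibers of \eqref{eq:tower}. We let $d^\times c$ give volume one to the units, and let $d\kappa$ be the Haar probability measure. Haar measures on quotients of lattices in a gallery are also normalized by monomials. Since $H_w$ is unipotent, the choice of $g$ does not affect them.

\subsection{Local invariants}

A choice of one lattice along each curve through $x$ determines a reflexive, hence free, $\hO_x$-module that agrees with $\hO_x^r$ away from those curves. The lattices $\Lambda_b$ and $U$ give modules $\cR_x\subset\cU_x\subset\hO_x^r$. A local configuration is \emph{integral} if $s=(s_i)$ lies in $\hO_x^r/\cR_x$, or equivalently in $\cU_x/\cR_x$.

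Fix an order in which to perform the steps of all the galleries. First come the steps that precede the middle steps, one at a time. Then all the middle steps are performed simultaneously. The remaining steps follow, one at a time. At each \emph{stage} of this process every curve carries a chamber. The \emph{modules of the stage} are the free modules determined by lattices of these chambers.

At a node, the two chambers induce two flags in the fiber at $x$ of any module of the stage. A basis of the fiber adapted to both flags lifts to a basis of the module adapted to both chambers. Indeed, lift it along each curve, glue at $x$, and lift to $\hO_x$. All modules of the stage are monomial in this basis. Hence the relative position of the two flags in one module determines it in all the others. We denote it by $\sigma\in\mathfrak S_r$, using the module given by the lattices $\Lambda_0$.

Consider a step along $E_i$ with block $a,\dots,a+\rho-1$. Let $\cV\supset\cV'$ be the modules given by $\Lambda_a\supset\Lambda_{a+\rho}$. On the other curve through $x$, if there is one, use the member of the current chamber that has the same index as $U$. Then $W=\cV/\cV'$ is free of rank $\rho$ over $\hO_{E_i,x}$. It carries the old and the new flag, so the step has defects $d_k$ as in \eqref{eq:defects}. In the middle step $\cV=\cU_x$. An integral $s$ then has an image in $W$, and its defects $d'_k$ are finite because all $c_\alpha$ are nonzero.

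\begin{definition}
The \emph{invariant} $\nu$ of an integral local configuration is the list of all these defects, together with the list of the $\sigma$ at all stages if $x$ is a node.
\end{definition}

A \emph{graded line} is a quotient of two modules of one stage that are given by consecutive lattices along one curve and by the same lattice along the other. It is a lattice in a standard line, so it has an order at $x$.

\begin{lemma}\label{lem:orders}
The types and $\nu$ determine the following integers, by rules independent of the field:
\begin{enumerate}
\item the orders of all graded lines at all stages;
\item the orders of the $c_\alpha$;
\item the logarithms to base $q_x$ of the volumes of $\hO_x^r/\cR_x$ and $\cU_x/\cR_x$.
\end{enumerate}
If $x$ is not a node, these integers are linear functions of $\nu$.
\end{lemma}

\begin{proof}
Initially the graded lines of $\hO_x^r$ have order zero. Within a stage, the monomial description shows that $\sigma$ and the orders for one module determine the orders for all modules. Consecutive stages share the module $\cV$. In it, the map $\det L'_{\rho-k}\to\det(W/L_k)$ vanishes to order $d_k$, and up to sign it is the identity of a product of standard lines. This determines the new orders from the old ones and proves (1). The defect $d'_k$ is the order of one $c_\alpha$ plus a signed sum of orders of graded lines, which gives (2). The relative volume of two modules of a stage is a product of volumes of graded lines and their inverses. Passing through the shared modules gives (3).
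\end{proof}

\subsection{Universality}

Let $c$ have the orders prescribed by $\nu$. Let $p_\nu(c)$ be the volume of the set of integral local configurations with coefficients $c$ and invariant $\nu$. The measure is the product of the $d\xi$, and of $d\kappa_j$ when $x=x_j$. Let $p_\nu$ be the average of $p_\nu(c)$ over all such $c$.

\begin{proposition}\label{prop:local}
The number $p_\nu$ is universal as a function of $q_x$. If $x$ is not a node, then $p_0=1$.
\end{proposition}

\begin{proof}
Write $q$ for $q_x$. Normalize the measure on each step as in Lemma~\ref{lem:block}, and integrate $s$ over $\cU_x/\cR_x$ with the probability measure, without fixing $c$. By Lemma~\ref{lem:orders}, on the locus with invariant $\nu$ this measure differs from $d^\times c\,d\xi$ by a power of $1-q^{-1}$ times a power of $q$, both determined by $\tau$ and $\nu$.

The images of $s$ in the modules $W$ of the middle step are distributed as the images of a random element of $\cU_x$, whatever the later steps are. So we may integrate over $s$ during the middle step. The initial $\sigma$ is the identity at a node of $E$. At $x_j$ it is random, with probability $q^{\ell(\sigma)}/[r]_q!$. It therefore suffices to prove the following claim: for each transition between stages, the measure of the choices with given defects and given new position $\sigma'$ depends on the past only through $\sigma$, and is universal. We treat a node. At other points one omits the second curve.

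\emph{An ordinary step.} The new line in $W$ is spanned by $f_2+\lambda f_1$, where $f_1,f_2$ is a basis and $f_1$ spans the old line. The defect is $d=\max(0,-\ord\lambda)$. For $d>0$ the measure is $q^d-q^{d-1}$, and the flag in the fiber of $\cV$ does not change. For $d=0$ that flag moves to each of the other $q$ members of its pencil with measure $q^{-1}$. The claim follows from Lemma~\ref{lem:hecke}.

\emph{The middle step.} Number the two curves $1,2$. Let $V$ be the fiber of $\cU_x$, and let $F_1,F_2$ be the old flags in $V$. Let $f_i(F_i,F_i',\bar s)$ be the measure of the pairs, consisting of a new flag along the $i$th curve and a section of $\cU_x$ along that curve, that have the prescribed defects and reduce to $(F_i',\bar s)$. It vanishes unless $F_i$ and $F'_i$ agree outside the block. Otherwise it is $q^{\rho-r}$ times the function of Lemma~\ref{lem:block}. So $f_i$ is a universal function on triples in $V$.

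Given $\bar s$, the restrictions of a random element of $\cU_x$ to the two curves are independent and uniform. The required measure is thus
\begin{equation}\label{eq:node}
q^r\sum_{\bar s\in V}\ \sum_{\operatorname{pos}(F_1',F_2')=\sigma'}f_1(F_1,F_1',\bar s)\,f_2(F_2,F_2',\bar s).
\end{equation}
This depends on $(F_1,F_2)$ only through $\sigma$. We may therefore average it over the $q^{\ell(\sigma)}$ choices of $F_2$ with $F_1$ fixed. By Lemma~\ref{lem:hecke}, summing $f_2$ over $F_2$ and $F_2'$ gives a universal function of $(F_1,F_1',\bar s)$. The remaining sum is over finitely many types, each of which occurs a universal number of times. This proves the claim.

Finally, away from the nodes, $\nu=0$ means that at every level of \eqref{eq:tower} the choice lies in a set of volume one. Hence $p_0=1$.
\end{proof}

\section{Mean value identity}\label{sec:mean}

The purpose of this section is to express the global count as a product of the local volumes $p_\nu$.

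We use the mean value theorem for unipotent groups, in the following form \cite[\S2.4]{Weil}. Let $H\subset G$ be split connected unipotent groups over a global function field $K$ with adele ring $\A$, and let $\Xi=G/H$. For measurable $\Phi\geq0$ on $\Xi(\A)$,
\begin{equation}\label{eq:weil}
\int_{G(\A)/G(K)}\ \sum_{\xi\in\Xi(K)}\Phi(g\xi)\,dg=\int_{\Xi(\A)}\Phi .
\end{equation}
Both measures are Tamagawa measures, and $G(\A)/G(K)$ has volume one.

\subsection{Removing the average}

Choose a large cycle $D\geq E$ in a sequence $(D_k)$ from Lemma~\ref{lem:sequence}. For $i\in I$, let $G_i$ be the reduction of $G$ modulo the ideal of $D$. Let $\A_i$ be the adele ring of $K_i$. Let $\fJ\subset\operatorname{Mat}_r(\sO_D)$ consist of the matrices that are strictly triangular on $E$, so that $G_i(K_i)$ is the generic stalk of $1+\fJ$ along $E_i$. Put $\mathcal K=\prod_{x\in E}(1+\widehat\fJ_x)$.

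\begin{lemma}\label{lem:approx}
We have $\prod_{i\in I}G_i(\A_i)=\mathcal K\cdot\prod_{i\in I}G_i(K_i)$.
\end{lemma}

\begin{proof}
Let $g=(g_x)$ be an adelic element. The lattices $\widehat\fJ_xg_x$ define a coherent sheaf $\fJ^g$ on $D$ with the same generic stalks as $\fJ$. Filter $\fJ$ by the matrices vanishing on $D_k$, for $E\leq D_k\leq D$, and refine this filtration by the diagonals of the matrices. The graded pieces are sums of copies of $\sO_E$ and of $\sO_{E_{i_k}}(-D_k)$. They are pure, and they have $H^1=0$ by Lemma~\ref{lem:sequence}.

Right multiplication by $g$ preserves the generic filtration and acts trivially on its graded pieces. Hence $\fJ^g$ has a filtration with the same pieces, and $H^1(\fJ^g)=0$. By the adelic description of $H^1$, we can write $g-1=(\gamma-1)-hg$ with $\gamma\in\prod G_i(K_i)$ and $h\in\prod\widehat\fJ_x$. Then $g=(1+h)^{-1}\gamma$.
\end{proof}

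Apply \eqref{eq:weil} to the product of the orbits $\Xi_{\tau_i,c_i}$, $i\in I$. If $\Phi$ is $\mathcal K$-invariant, Lemma~\ref{lem:approx} shows that the inner sum is constant. Therefore
\begin{equation}\label{eq:exact}
\sum_{\xi\in\prod\Xi_{\tau_i,c_i}(K_i)}\Phi(\xi)=\int_{\prod\Xi_{\tau_i,c_i}(\A_i)}\Phi .
\end{equation}

\subsection{The identity}

Give the set of configurations the counting measure in the variables $\xi_i$, $i\in I$, and the measure $d\kappa_j\,d^\times c_j\,d\xi_j$ for $j\in J$. Call a configuration \emph{integral} if it is integral at every closed point of $E$.

Let $(\nu_x)$ be a family of local invariants, almost all zero. Call it \emph{balanced} if, for each $i\in I$ and $\alpha\in A_i$, the orders that it prescribes for $c_\alpha$ form a divisor of degree $\deg(\cL_\alpha\otimes\cN^{-1})$ on $E_i$.

\begin{proposition}\label{prop:mean}
The measure of the set of integral configurations with invariants $(\nu_x)$ is zero unless $(\nu_x)$ is balanced. In the balanced case it equals
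\[
q^{h(\tau)}(q-1)^{\sum_{i\in I}|A_i|}\prod_{x\in E}p_{\nu_x},
\]
where the integer $h(\tau)$ depends only on $\tau$, $\Gamma$ and the degrees of $\cN$.
\end{proposition}

\begin{proof}
Fix the rational sections $c=(c_i)_{i\in I}$, with the prescribed divisors. Let $\phi_x$ be the indicator function of integrality with invariant $\nu_x$. At $x_j$, integrate it over the variables attached to $E_j$. A matrix in $\GL_r(\hO_x)$ lifting an element of $1+\widehat\fJ_x$ carries a local configuration to one with the same invariant, and it preserves $d\kappa_j$. So $\Phi=\prod\phi_x$ is $\mathcal K$-invariant.

The local measures $d\xi$ along $E_i$ are defined by the local generators of a tensor product of powers of $\sO_{E_i}(E_i)$ and $\cN|_{E_i}$, with exponents determined by $\tau_i$. Hence the Tamagawa measure is $q^{h(\tau)}$ times the product of the local measures. By \eqref{eq:exact}, the contribution of $c$ is $q^{h(\tau)}\prod_xp_{\nu_x}(c)$. In this product the factor at $x_j$ is already averaged over $c_j$.

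It remains to sum over $c$. Since $E_i\simeq\PP^1$, sections with the prescribed divisors exist exactly in the balanced case. They then form a torsor under $\prod_{i\in I}(\F_q^\times)^{A_i}$. The function $p_{\nu_x}(c)$ is invariant under diagonal matrices over $\hO_x$. If $x$ is not a node of $E$, it therefore equals $p_{\nu_x}$.

Suppose that $x=E_i\cap E_l$ with $i,l\in I$. The diagonal matrices and the constants $(\F_q^\times)^{A_l}$ together act transitively on the local values of $(c_i,c_l)$ with given orders. If $l$ is a leaf of the tree, averaging over these constants replaces $p_{\nu_x}(c)$ by $p_{\nu_x}$ and affects no other factor. Removing the leaves one at a time proves the formula.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:proof}

\subsection{The count as an integral}

The \emph{numerical class} of an integral configuration consists of $\tau$, the invariants $\nu_x$ at the nodes, and, for each $i\in I$, the sum $\sum\deg(x)\nu_x$ over the other closed points of $E_i$.

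\begin{lemma}\label{lem:weight}
We have $S_r=\sum_\tau\int\wt$, where the integral is over the integral configurations of type $\tau$ and $\wt\geq0$ is a universal function of the numerical class.
\end{lemma}

\begin{proof}
Give $Q=\prod_jB_j/y^{\mu_j}$ the Haar measure with $\vol(\sO_{\widetilde C})=1$. By Proposition~\ref{prop:lift},
\begin{equation}\label{eq:Sr}
S_r=\int_{m\in Q^r}\ \sum_{\cF}\vol(H^0(\cF))^{-r}\,dm .
\end{equation}
The sum runs over the negative framed quotients $\cF=\sO_Y^r/\cR$ in which the basis vectors map to $m$ away from $E$, and for which $H^0(\cF)$ contains $M_0$ with colength $n$. Since $\cF$ is pure, $\cR$ is locally free and is determined by its lattices along the curves $E_i$, $i\in I\sqcup J$.

For $i\in I$, a choice of admissible flag gives a chamber containing the lattice of $\cR$. The unique map $\cN\to\cF$ extending the framing gives the vector $s_i$. For $j\in J$, Example~\ref{ex:branch} attaches the $j$th component of $m$ to a pair $(\kappa_j,\xi_j)$. This map pushes
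\begin{equation}\label{eq:polar}
(1-q^{-r})\,|c_j|^{k_j}\,d\kappa_j\,d^\times c_j\,d\xi_j
\end{equation}
forward to Haar measure, for an integer $k_j$ depending only on $r$ and $\mu_j$. Indeed, modulo $y$ this is the polar decomposition of Haar measure on $K_j^r$. For fixed $\kappa_j$ and $c_j$, the measure $d\xi_j$ and the Haar measure in the remaining coefficients of $m$ are both $G$-invariant. At a point over $\Lambda^w$ their defining forms differ by a power of $c_j$, up to sign.

Conversely, a configuration defines $\cR$, flags on the $\cR|_{E_i}$, and a framing of $\cF=\sO_Y^r/\cR$. It is integral exactly when $s$ defines a map $\cN\to\cF$. Define its weight to be zero unless the flags are admissible, $\cF$ is negative, and $M=H^0(\cF)$ satisfies $\dim M/M_0=n$. In that case put
\[
\wt=\frac{\vol(M)^{-r}\prod_j(1-q^{-r})|c_j|^{k_j}}{\prod_{i\in I}\#\{\text{admissible flags on }\cR|_{E_i}\}} .
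\]
Then \eqref{eq:Sr} gives $S_r=\sum_\tau\int\wt$.

We check that the numerical class determines the weight. Whether the flag contains $\cS_i$ depends only on $\tau_i$, since $\cS_i$ has generic fiber $(\Lambda_b\cap yB_i^r)/y\Lambda_b$. By Lemma~\ref{lem:orders}, the numerical class determines the degrees of the flags and the orders of the $c_j$. By the end of \S\ref{sec:lifts}, it therefore determines admissibility, negativity and the denominator.

For the volume of $M$, let $\cF_i$ be the generic stalk of $\cF$ along $E_i$. Since $H^1(\cF)=0$, there is an exact sequence
\[
0\longrightarrow M\longrightarrow\prod_{x\in E}\hO_x^r/\cR_x\longrightarrow\prod_{i\in I}(\cF_i\otimes_{K_i}\A_i)/\cF_i\longrightarrow0 .
\]
So $\vol(M)$ is the volume of the middle term in $Q\times\prod_i\cF_i\otimes\A_i$, with Tamagawa measures on the adelic factors. Explicitly,
\[
\vol(M)=q^{\sum\chi(\cL_\alpha)}\prod_{j\in J}|c_j|^{-\mu_j}\prod_{x\in E}\vol(\hO_x^r/\cR_x),
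\]
where the sum runs over $i\in I$ and the monomials of $B_i^r/\Lambda^w_b$. By Lemma~\ref{lem:orders}, this is a power of $q$ determined by the numerical class. Finally, $q^{\dim M/M_0}=\vol(M)/\vol(M_0)$, and $\vol(M_0)$ is universal by \eqref{eq:delta} and Lemma~\ref{lem:linebundles}.
\end{proof}

\begin{lemma}\label{lem:finite}
Fix $(Y,\widetilde C,\cN)$, $n$ and $r$. As the ground field runs through all finite extensions of $\F_q$, the integral configurations of nonzero weight have only finitely many numerical classes.
\end{lemma}

\begin{proof}
Choose a nonzero $f\in R$ in the ideal of $C$, and let $D$ be the exceptional part of its divisor. Since $f$ kills $\cF=\cF_M$, we have $fB_i^r\subset\Lambda_b\subset B_i^r$. So only finitely many types occur. It remains to bound the defects.

Let $\cR'\supset\cR$ be defined by the lattices $\Lambda_b$ for $i\in I$ alone. Then $\cF'=\sO_Y^r/\cR'$ is a quotient of $\sO_D^r$. The kernel of $\cF\to\cF'$ is supported on the affine curve $\widetilde C$, so $H^0(\cF')$ is a quotient of $M/H^0(\sO_Y(-D))M$. Since $M$ has at most $Z\cdot\widetilde C$ generators, $\chi(\cF')=h^0(\cF')$ is bounded. Thus $\cR'$ lies in finitely many Quot schemes.

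We have $\cR'(-\widetilde C)\subset\cR\subset\cR'$. Hence the bundles $\cR|_{E_i}$, their subbundles $\cS_i$, and their admissible flags vary in bounded families. Every lattice of the gallery is a finite sum of intersections of lattices of its first and last chambers, because its index set is upward closed for $\prec$. Sums, intersections and saturations preserve boundedness. So the degrees of the graded line bundles on $E_i$ are bounded at every stage, for indices in any fixed range. Each total defect along $E_i$ is the degree of a line bundle built from these and $\cN$. Since defects are nonnegative, this bounds all defects along $E_i$, $i\in I$.

For $j\in J$, we have $\fm^nM\subset M_0\subset\sO_{\widetilde C}$, so the entries of $m$ have poles of bounded order. They generate an $\sO_{\widetilde C}$-module containing $1$. In the basis $\kappa_j$, the reduction of $m_0$ modulo $y$ therefore has order at most zero. Hence $m_0^{-1}$ and the $m_a/m_0$ also have poles of bounded order. So $c_j$ has bounded order, and $\xi_j$ is obtained from $(\Lambda^w,\mu_j,c_j\eps_0)$ by a matrix $g\in G$ such that $g$ and $g^{-1}$ have poles of bounded order. This bounds the defects along $E_j$.
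\end{proof}

\subsection{Finite fields}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Being balanced depends only on the numerical class. By Proposition~\ref{prop:mean}, the measure of the configurations in a balanced class is the product of $q^{h(\tau)}(q-1)^{\sum|A_i|}$, the factors $p_{\nu_x}$ at the nodes, and, for each $i\in I$, one coefficient of the series
\begin{equation}\label{eq:euler}
\prod_{d\geq1}\Big(\sum_\nu p_\nu(q^d)\,\mathbf t^{\,d\nu}\Big)^{n_{i,d}(q)} .
\end{equation}
Here $\mathbf t$ has one variable for each defect along $E_i$, and $p_\nu(q^d)$ is the local volume at a point of degree $d$. The exponent $n_{i,d}(q)$ is the number of closed points of degree $d$ of $E_i$ that are not nodes. It is a polynomial in $q$ depending only on $d$ and the valency of $i$ in $\Gamma$. Since $p_0=1$ and defects are nonnegative, every coefficient of \eqref{eq:euler} is universal by Proposition~\ref{prop:local}.

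By Lemma~\ref{lem:weight}, $S_r$ is thus a sum of universal terms, indexed by numerical classes. Fix one triple $(Y,\widetilde C,\cN)$ with the given discrete data, over some field $\F_{q_0}$. By Lemma~\ref{lem:finite}, all but finitely many of the corresponding rational functions vanish at every power of $q_0$. They therefore vanish identically. So $S_r$ is universal, and Lemma~\ref{lem:vandermonde} completes the proof.
\end{proof}

As explained in \S\ref{sec:setup}, the point counts of $\Hilb^n(C)$ and $\SP^n(C)$ are now given by rational functions depending only on $\Gamma$. A rational function with rational coefficients that takes integer values at infinitely many integers is a polynomial. A polynomial that counts the points of a variety over all extensions of a finite field has integer coefficients, by rationality of the zeta function. This proves Theorem~\ref{thm:A}(1).

\subsection{The complex case}\label{subsec:complex}

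Let $\Bbbk=\C$. By \cite[Theorem~3.8]{Ar2}, the isolated singularity $X$ is the completion of an algebraic surface at a point. The resolution $Y$ is the blowup of an $\fm$-primary ideal, so it is algebraic too.

Put $\delta=\dim\sO_{\widetilde C}/\sO_C$. By \eqref{eq:delta} and Lemma~\ref{lem:linebundles}, it depends only on $\Gamma$. We have $\fm^\delta\sO_{\widetilde C}\subset\sO_C$. Therefore every module parametrized by $\Hilb^n(C)$ or $\SP^n(C)$ lies between $\sO_{\widetilde C}(-(\delta+n)Z)$ and $\sO_{\widetilde C}(nZ)$. Both varieties are thus determined by the finite-length module
\[
T=\sO_{\widetilde C}(nZ)/\sO_{\widetilde C}(-(\delta+n)Z)
\]
and its element $1$. These depend only on $Y$ and on finite jets of the branches $E_j$.

Spread out the surface, its resolution and these jets over a finitely generated subring of $\C$. After localizing it, we may assume that the fibers are split good resolutions of rational singularities with graph $\Gamma$, and that $T$ and its quotient by the submodule generated by $1$ are free. At any point with values in a finite field, extend the jets to formal branches. Part (1) shows that the fibers of the spread-out moduli schemes have $H_{\Gamma,n}(q)$ and $P_{\Gamma,n}(q)$ points.

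Katz's theorem \cite[Theorem~6.1.2]{Katz} states that a complex variety with a spreading out whose fibers over finite fields are counted by a polynomial $P$ has Hodge--Deligne polynomial $P(uv)$. This proves Theorem~\ref{thm:A}(2). \qed

\section{Non-rational surfaces}\label{sec:converse}

We prove Theorem~\ref{thm:C} by varying the delta invariant. Examples of this phenomenon on particular non-rational surfaces appear in \cite{CLMN}.

\begin{lemma}\label{lem:degree}
Let $C$ be a reduced complex curve germ with $b$ branches and delta invariant $\delta$. Then $(1-t)^b\sum_n\chi(\SP^n(C))t^n$ is a polynomial of degree $2\delta$.
\end{lemma}

\begin{proof}
We recall the standard argument, as in \cite{PT}. Choose an integral projective rational curve $\overline C$ that has the germ $C$ at one point and is smooth elsewhere. Let $\overline J$ be its compactified Jacobian. Let $a_n$ be the Euler number of the space of stable pairs on $\overline C$ with cokernel of length $n$. The series in the statement equals $(1-t)^2\sum a_nt^n$. The fiber of the Abel map over a sheaf $F$ is $\PP H^0(F)$. Riemann--Roch and Serre duality give
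\[
a_n-a_{2\delta-2-n}=(n+1-\delta)\chi(\overline J)\qquad(n\in\Z).
\]
So the second differences $a_n-2a_{n-1}+a_{n-2}$ are invariant under $n\mapsto2\delta-n$. They vanish for $n<0$ and equal $1$ for $n=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
One direction is Theorem~\ref{thm:A}. For the other, let $Y$ be a good resolution of a small Stein representative of $X$, and suppose that $p_g=h^1(\sO_Y)>0$. We use the vanishing $H^1(\omega_Y\otimes\cP)=0$ for nef $\cP$ \cite{Lau}. It provides a cycle $D>0$ such that $H^1(\cP)=H^1(\cP|_D)$ whenever $\cP$ has degree zero on all exceptional curves.

Choose a nonzero $\theta\in H^1(\sO_Y)$ and put $\cP_\lambda=\exp(\lambda\theta)$. If $h^0(\cP_\lambda|_D)$ were independent of $\lambda$, the section $1$ of $\sO_D$ would extend to first order, by base change. Its obstruction is $\theta|_D\neq0$. Hence some $\cP=\cP_\lambda$ has $h^1(\cP)\neq p_g$.

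Choose a cycle $D'>0$ such that $\sO_Y(-D')$ and $\cP^{-1}(-D')$ are globally generated and have positive degree on all exceptional curves. General sections of these bundles vanish on smooth curves transverse to $E$. Their images $C_1,C_2\subset X$ have the same graph.

The group $H^0(\cP(D')|_{D'})$ is dual to $H^1((\omega_Y\otimes\cP^{-1})|_{D'})=0$. So
\[
h^1(\cP(D'))=h^1(\cP)-\chi(\sO_{D'}(D')),
\]
and the same holds with $\sO_Y$ in place of $\cP$. The ideal sequence of $\widetilde C_k$ gives $\delta(C_k)=h^1(\sO_Y(-\widetilde C_k))-p_g$. Therefore $\delta(C_2)-\delta(C_1)=h^1(\cP)-p_g\neq0$. By Lemma~\ref{lem:degree}, the two sequences of Euler numbers differ.
\end{proof}

\section{Examples and explicit results}\label{sec:examples}

\subsection{Space curves and compactified Jacobians}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
(1) Du Val singularities are rational. Suppose that $C$ is reduced and that $f\in I_C$ has quadratic part of rank at least two. Add to $f$ a general element of $(x,y,z)^2I_C$, which leaves its $2$-jet unchanged. The resulting surface is smooth away from $C$ by Bertini's theorem. It is also smooth at the generic points of $C$, since $C$ is reduced. So it is smooth or has an isolated singularity of type $A$.

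(2) Put $q=uv$. Let $\zeta(t)$ be the generating series of Hodge--Deligne polynomials of the stable pair spaces of $\overline C$, indexed by the length of the cokernel. For large length these spaces are projective bundles over the compactified Jacobian $\overline J$. Hence $(1-t)(1-qt)\zeta(t)$ is a polynomial in $t$, and its value at $t=1$ is the Hodge--Deligne polynomial of $\overline J$. Stratifying by the support of the cokernel gives
\[
(1-t)(1-qt)\zeta(t)=(1-ut)^g(1-vt)^g\prod_p\Big((1-t)^{b_p}\sum_nP_{\Gamma_p,n}(q)t^n\Big),
\]
where $b_p$ is the number of branches at $p$. The case of a rational curve with one singular point shows that each factor of the product lies in $\Z[q,t]$. Let $J_{\Gamma_p}$ be its value at $t=1$.
\end{proof}

\subsection{Branches on toric surfaces}

Let $X$ be a complex toric surface germ, with monoid of characters $\mathsf M$. Let $C\subset X$ be a reduced branch that is not contained in the toric boundary. Let $\mathsf S\subset\Z_{\geq0}$ be the image of $\mathsf M$ under the order of vanishing along $C$.

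\begin{proposition}\label{prop:toric}
Suppose that $\mathsf S$ generates $\Z$. Then $\Hilb^n(C)$ has the same Hodge--Deligne polynomial as the $n$th punctual Hilbert scheme of $\C[[\mathsf S]]$. In particular, $\chi(\Hilb^n(C))$ is the number of ideals of the semigroup $\mathsf S$ whose complement has $n$ elements.
\end{proposition}

\begin{proof}
The order of vanishing is a primitive vector in the interior of the cone of $X$. Choose a toric resolution whose fan contains the ray through it. The strict transform of $C$ meets the corresponding exceptional curve transversely, at a point of its open orbit. The same is true of the closure of the corresponding one-parameter subgroup, whose completed local ring is $\C[[\mathsf S]]$. Apply Theorem~\ref{thm:A}, and count the torus-fixed ideals of the monomial curve.
\end{proof}

\begin{example}
Let $X$ be $xy=z^d$, and let $x$ and $z$ have coprime orders $a$ and $b$ along $C$. Then $\mathsf S=\langle a,b,db-a\rangle$. The curves of \cite[Theorem~E]{DPSV} are monomial curves of this kind with $d$ dividing $a$.

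For large $n$, Proposition~\ref{prop:toric} shows that $\chi(\Hilb^n(C))$ is the number of translation classes of nonempty $\mathsf S$-stable subsets of $\Z$ that are bounded below. Given such a subset, let $u_k$ be its least element congruent to $ka$ modulo $b$, and write $u_{k+1}=u_k+a-bl_k$ for $k\in\Z/b$. Stability means $0\leq l_k\leq d$, and we have $\sum l_k=a$. Translation rotates the sequence $(l_k)$, and rotation acts freely because $a$ and $b$ are coprime. Therefore
\[
\chi(\Hilb^n(C))=\frac1b\,[t^a]\,(1+t+\dots+t^d)^b\qquad(n\gg0).
\]
By the cycle lemma, this is the number of rational Dyck paths with $b$ horizontal and $a$ vertical steps and with at most $d$ consecutive vertical steps.
\end{example}

\subsection{Unions of lines}

The cone over a rational normal curve is a rational singularity. By Theorem~\ref{thm:A}, the Hodge--Deligne polynomials of the Hilbert schemes of a union of $b$ distinct lines of this cone do not depend on the positions of the lines. The cone over a smooth plane cubic behaves differently. Any three of its lines have the same graph, but $\Hilb^2$ is $\PP^1$ when they are coplanar and $\PP^2$ when they are not. So Theorem~\ref{thm:A} also fails for Hilbert schemes if rationality is dropped.

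\begin{thebibliography}{CLMN}

\bibitem[Ar1]{Ar1} M.~Artin, \emph{On isolated rational singularities of surfaces}, Amer. J. Math. \textbf{88} (1966), 129--136.

\bibitem[Ar2]{Ar2} M.~Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969), 23--58.

\bibitem[AV]{AV} M.~Artin and J.-L.~Verdier, \emph{Reflexive modules over rational double points}, Math. Ann. \textbf{270} (1985), 79--82.

\bibitem[BRV]{BRV} D.~Bejleri, D.~Ranganathan and R.~Vakil, \emph{Motivic Hilbert zeta functions of curves are rational}, arXiv:1710.04198.

\bibitem[BS]{BS} J.~Bryan and D.~Steinberg, \emph{Curve counting invariants for crepant resolutions}, Trans. Amer. Math. Soc. \textbf{368} (2016), 1583--1619.

\bibitem[CDG]{CDG} A.~Campillo, F.~Delgado and S.~M.~Gusein-Zade, \emph{Poincar\'e series of curves on rational surface singularities}, Comment. Math. Helv. \textbf{80} (2005), 95--102.

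\bibitem[CLMN]{CLMN} J.~I.~Cogolludo-Agust\'in, T.~L\'aszl\'o, J.~Mart\'in-Morales and A.~N\'emethi, \emph{Delta invariant of curves on rational surfaces I. The analytic approach}, arXiv:1911.07539.

\bibitem[DPSV]{DPSV} D.-E.~Diaconescu, M.~Porta, F.~Sala and A.~Vosoughinia, \emph{Flops and Hilbert schemes of space curve singularities}, arXiv:2303.17154.

\bibitem[FGT]{FGT} M.~Finkelberg, V.~Ginzburg and R.~Travkin, \emph{Mirabolic affine Grassmannian and character sheaves}, Selecta Math. \textbf{14} (2009), 607--628.

\bibitem[HJO]{HJO} Y.~Huang, R.~Jiang and A.~Oblomkov, \emph{Sheaves on nodal singularities I}, arXiv:2610.34676.

\bibitem[Kap]{Kap} M.~Kapranov, \emph{Double affine Hecke algebras and 2-dimensional local fields}, J. Amer. Math. Soc. \textbf{14} (2001), 239--262.

\bibitem[Kat]{Katz} N.~Katz, appendix to T.~Hausel and F.~Rodriguez-Villegas, \emph{Mixed Hodge polynomials of character varieties}, Invent. Math. \textbf{174} (2008), 555--624.

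\bibitem[KT]{KT} O.~Kivinen and C.-C.~Tsai, \emph{Shalika germs for tamely ramified elements in $GL_n$}, arXiv:2209.02509.

\bibitem[Lau]{Lau} H.~Laufer, \emph{On rational singularities}, Amer. J. Math. \textbf{94} (1972), 597--608.

\bibitem[Lip]{Lip} J.~Lipman, \emph{Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. IH\'ES \textbf{36} (1969), 195--279.

\bibitem[Lu]{Luan} Y.~Luan, \emph{Hilbert scheme of points on non-reduced nodal curves}, arXiv:2604.03111.

\bibitem[Mau]{Mau} D.~Maulik, \emph{Stable pairs and the HOMFLY polynomial}, Invent. Math. \textbf{204} (2016), 787--831.

\bibitem[Mel]{Mel} A.~Mellit, \emph{Poincar\'e polynomials of character varieties, Macdonald polynomials and affine Springer fibers}, Ann. of Math. \textbf{192} (2020), 165--228.

\bibitem[Neu]{Neu} W.~Neumann, \emph{A calculus for plumbing applied to the topology of complex surface singularities and degenerating complex curves}, Trans. Amer. Math. Soc. \textbf{268} (1981), 299--344.

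\bibitem[Ob1]{Ob1} A.~Oblomkov, \emph{Cabling and equisingularity for lattice counts on plane curve singularities}, arXiv:2611.39280.

\bibitem[Ob2]{Ob2} A.~Oblomkov, \emph{Motivic polynomiality and elliptic Hall operators for plane branches}, arXiv:2612.10126.

\bibitem[ORS]{ORS} A.~Oblomkov, J.~Rasmussen and V.~Shende, \emph{The Hilbert scheme of a plane curve singularity and the HOMFLY homology of its link}, Geom. Topol. \textbf{22} (2018), 645--691.

\bibitem[OS]{OS} A.~Oblomkov and V.~Shende, \emph{The Hilbert scheme of a plane curve singularity and the HOMFLY polynomial of its link}, Duke Math. J. \textbf{161} (2012), 1277--1303.

\bibitem[PT]{PT} R.~Pandharipande and R.~P.~Thomas, \emph{Stable pairs and BPS invariants}, J. Amer. Math. Soc. \textbf{23} (2010), 267--297.

\bibitem[Sch]{Sch} O.~Schiffmann, \emph{Indecomposable vector bundles and stable Higgs bundles over smooth projective curves}, Ann. of Math. \textbf{183} (2016), 297--362.

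\bibitem[Su]{Su} T.~Su, \emph{A counterexample to the Oblomkov--Rasmussen--Shende conjecture}, arXiv:2612.49281.

\bibitem[Tr]{Tr} R.~Travkin, \emph{Mirabolic Robinson--Schensted--Knuth correspondence}, Selecta Math. \textbf{14} (2009), 727--758.

\bibitem[We]{Weil} A.~Weil, \emph{Adeles and algebraic groups}, Progress in Mathematics \textbf{23}, Birkh\"auser, 1982.

\end{thebibliography}

\end{document}
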